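\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}

\title{Toric Ricci-flat $4$-manifolds: from Riemannian Kerr to arbitrary infinite chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every bi-infinite sequence of signs is realized by the chain of fixed points of a complete toric Ricci-flat $4$-manifold with holonomy $SO(4)$, bounded geometry and volume growth $r^{10/3}$. The proof rests on an exact parametrization of all complete simply connected toric Ricci-flat $4$-manifolds, with no assumption on topology or asymptotics. They correspond bijectively to pairs of meromorphic Herglotz functions satisfying an explicit integrality condition. Riemannian Kerr corresponds to a pair of M\"obius maps.
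\end{abstract}
\tableofcontents

\section{Introduction}

The Riemannian Kerr metric on $S^2\times\R^2$ is complete and Ricci-flat. It has a $2$-torus of isometries whose two fixed points are joined by an invariant sphere. Dixon \cite{D} studied it as an ambitoric metric in the sense of \cite{ACG}, and went on to describe complete regular ambitoric $4$-orbifolds by two functions of one variable, subject to a lattice condition at each edge. Here we ask which complete Ricci-flat metrics appear when only the torus is kept. We call a Riemannian $4$-manifold \emph{toric} if a $2$-torus $\T$ acts on it effectively, isometrically and with a fixed point. The universal cover of a toric manifold is toric.

Much is known when the curvature decays and there are finitely many fixed points. Biquard and Gauduchon \cite{BG} classified the Hermitian ALF examples. Kunduri and Lucietti \cite{KL} and Li and Sun \cite{LS1} solved the equations for every finite chain of spheres, up to cone singularities, and Li and Sun removed the singularities for an infinite family of chains. Andersson, Dahl and Nilsson \cite{ADN} proved a closed formula for all of these metrics.

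Much less is known with infinitely many fixed points. There are the hyperk\"ahler metrics of Anderson, Kronheimer and LeBrun \cite{AKL}. The other examples that we know in the literature are periodic: the Myers--Korotkin--Nicolai metrics \cite{KRWY}, and a metric which Ozuch \cite{O} obtained as a limit of compact Einstein metrics. Our main result shows that no periodicity is needed.

\begin{theorem}\label{thmChains}
For every sequence $(\epsilon_j)\in\{\pm1\}^{\mathbb Z}$ there is a complete simply connected toric Ricci-flat $4$-manifold whose non-free orbits form a bi-infinite chain of spheres with self-intersection numbers $\frac12(\epsilon_j+\epsilon_{j+1})$. It has holonomy $SO(4)$, bounded curvature and positive injectivity radius, and its balls of large radius $r$ have volume comparable to $r^{10/3}$.

Two of these manifolds can be homothetic only if their sequences of self-intersection numbers agree up to shift, reversal and sign. In particular, uncountably many of them are distinct and aperiodic.
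\end{theorem}

Away from the chain, all of these metrics approach the Kasner geometry with exponents $(\frac23,\frac23,-\frac13)$; see lemma \ref{lemKasner}. We do not prove that the sequence determines the metric.

The proof needs estimates which do not depend on the number of fixed points. They come from a classification which, like the ambitoric one, is in terms of two functions of one variable and a lattice condition.

\begin{defn}
A \emph{Herglotz function} is a meromorphic function on $\C$ which is real on $\R$ and has non-negative imaginary part on the upper half-plane $\HH$. A \emph{Herglotz pair} is a pair $(m_+,m_-)$ of Herglotz functions with $m_\pm(0)=-1$. Its \emph{reflection} is the pair $\check m_\pm(k)=1/m_\pm(-k)$.

Suppose that $m_++m_-$ has a positive zero, and let $l$ be the least one. The pair is \emph{integral} if
\begin{equation}\label{eqnIntegral}
 (k\,m_\pm)'(l)=1\pm a\qquad\text{for some }a\in\mathbb Z.
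\end{equation}
Its \emph{shift} is then the Herglotz pair $\hat m_\pm$ given by
\begin{equation}\label{eqnShift}
 \hat m_\pm(k-l)=\frac{-1}{\mu_\pm(k)\mp a},\qquad \mu_\pm(k)=\frac{k\,m_\pm(k)-l\,m_\pm(l)}{k-l}.
\end{equation}
A pair is \emph{admissible} if both it and its reflection can be shifted repeatedly, either forever or until the sum has no positive zero.
\end{defn}

A \emph{marking} of a toric manifold is a fixed point together with an ordered pair $(v_{-1},v_0)$ of generators of the two circles which fix a surface through it.

\begin{theorem}\label{thmClass}
Marked complete simply connected toric Ricci-flat $4$-manifolds, up to equivariant isometry, correspond bijectively to admissible Herglotz pairs. The functions $-z\,m_\pm(z)$ are the Ernst potentials of $v_{-1}$ on the surface fixed by $v_0$. The metric is recovered from them by the Riemann--Hilbert problem \eqref{eqnRH}. The integers $a$ are the self-intersection numbers of the invariant spheres.
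\end{theorem}

\begin{cor}\label{corStructure}
Let $M$ be a complete simply connected toric Ricci-flat $4$-manifold. Then $M$ has at least cubic volume growth. It has finitely many fixed points if and only if $m_\pm$ are rational. Either $M$ is a Gibbons--Hawking space, or all its invariant spheres have self-intersection $0$ or $\pm1$.
\end{cor}

Several ingredients come from earlier work. The linear system of Kinnersley and Chitre, and the local recovery of a solution from its axis values by a Riemann--Hilbert problem, are classical \cite{HE,Al}. The Herglotz property is the counterpart of the positivity of the measure in the finite formula of \cite{ADN}. Maximum principles for the Weyl curvature of toric Einstein metrics appear in \cite{LS2,CD,BL}, and we claim no novelty for the identity in the appendix. The ideas of using only three isotropy circles, and of adjusting lengths to remove cone angles, are due to Li and Sun \cite{LS1,LS2}.

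\subsection{Toric Ricci-flat metrics and their moment maps}\label{secSetup}

We recall the standard reduction; see \cite{LS1,ADN}. Let $(M,g)$ be complete, simply connected, toric and Ricci-flat. The orbit space $B$ is a non-compact simply connected surface. Its boundary consists of geodesic edges, called \emph{rods}, which meet at right angles at the images of the fixed points, called \emph{corners}. Over the interior the action is free and $g=h+G$, where $h$ is the metric of $B$ and $G$ is a family of inner products on the Lie algebra $\mathfrak t$.

A marking gives an area form on $\mathfrak t$ with $\det(v_{-1},v_0)=1$. We set
$$\rho=\sqrt{\det G},\qquad G(x,y)=\det(x,Sy),\qquad J=S/\rho,\qquad \Phi=G/\rho.$$
Then $J^2=-1$, and $\Phi$ takes values in the hyperbolic plane $\mathcal H$ of unimodular inner products, which has curvature $-1$ and distance $d$. For $x\in\mathfrak t$, the Busemann function $\log\Phi(x,x)$ is convex and $1$-Lipschitz on $\mathcal H$.

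The function $\rho$ is harmonic on $B$. Let $z$ be its conjugate, chosen to vanish at the marked corner and to be positive on the rod of $v_0$. Put $\zeta=z+i\rho$ and $\partial=\partial/\partial\zeta$. Where $d\rho\ne0$ we have $h=e^{2\nu}|d\zeta|^2$, and the Ricci-flat equations are
\begin{equation}\label{eqnEinstein}
 \bar\partial(J\partial S)+\partial(J\bar\partial S)=0,\qquad 2\partial\nu=-\frac i\rho\det\partial S.
\end{equation}
The first says that $\Phi$ is a harmonic map on $\R^3$ with cylindrical coordinates $(\rho,z)$. Subharmonicity will always refer to this $\R^3$.

By \eqref{eqnEinstein} there are real $\End(\mathfrak t)$-valued functions $H_\pm$, vanishing at the marked corner, with
\begin{equation}\label{eqnH}
 A_\pm:=\partial H_\pm=\pm\tfrac12(1\mp iJ)\partial S,\qquad S=H_+-H_-.
\end{equation}
Up to signs, the functions $\det(y,H_\pm x)$ are the moment maps of $y$ for the self-dual and anti-self-dual parts of $dx^\flat$, which are closed forms. So $H_\pm$ are real analytic on $M$. The \emph{Ernst potentials} of $x$ are $E_\pm=\pm\det(x,H_\pm x)$. Their sum is $G(x,x)$ and their difference is the twist potential.

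Choose $\ell\in\mathfrak t\otimes\C$ with $J\ell=i\ell$ and $\det(\ell,\bar\ell)=i$. There are numbers $\alpha_\pm$ with
$$2A_+\ell=\ell,\qquad 2A_+\bar\ell=\alpha_+\ell,\qquad 2A_-\bar\ell=\bar\ell,\qquad 2A_-\ell=\alpha_-\bar\ell .$$
Since $\partial S=A_+-A_-$, for a tangent vector $\xi\in\C$ we get
\begin{equation}\label{eqnAlpha}
 |d\Phi(\xi)|=\frac{|\alpha_+\xi-\bar\alpha_-\bar\xi|}{2\rho},\qquad 2\partial\nu=\frac{i(1-\alpha_+\alpha_-)}{4\rho}.
\end{equation}

\begin{lemma}\label{lemAxis}
A solution $G$ which is analytic in $(\rho^2,z)$ near a point of the rod of $v_0$ is determined by the values on the rod of the Ernst potentials of $v_{-1}$.
\end{lemma}
\begin{proof}
The Ernst equations $(E_++E_-)\Delta E_\pm=2|\nabla E_\pm|^2$ on $\R^3$ determine the coefficients of $\rho^{2n}$ in $E_\pm$ recursively. The twist potential then determines the differential of $G(v_{-1},v_0)/G(v_{-1},v_{-1})$, and this ratio vanishes on the rod. The last entry of $G$ follows from $\det G=\rho^2$.
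\end{proof}

\section{Moment maps from a Riemann--Hilbert problem}

\subsection{The Riemann--Hilbert problem}

A Herglotz function which is finite at $0$ has an expansion
\begin{equation}\label{eqnExpansion}
 m(k)=m(0)+\beta_\infty k+\sum_x\beta_x\Big(\frac1{x-k}-\frac1x\Big),\qquad \beta_\infty,\beta_x\ge0,\quad \sum_x\frac{\beta_x}{x^2}<\infty,
\end{equation}
where $x$ runs over its poles. Substituting this into \eqref{eqnShift} shows that $\mu_\pm$, and hence $\hat m_\pm$, are Herglotz.

Fix a Herglotz pair. Let $f_\pm(k)$ be nowhere vanishing real entire multiples of $v_{-1}\pm m_\pm(k)v_0$, with $f_\pm(0)=v_{-1}\mp v_0$. Put $D=\det(f_+,f_-)$, so that $D(0)=2$. Let $Z\subset\R$ consist of $0$ and the zeros of $D$. We number its points $z_j$ increasingly, with $z_0=0$, and put $z_{\pm1}=\pm\infty$ if that point is missing. On $[0,z_1)$ the functions $m_\pm$ are non-decreasing with negative sum, so they take values in $[-1,1)$.

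Consider the symmetric tensor $\mathcal M=f_+\odot f_-/D$. Its value on the covector with components $(t,1)$ is
$$\frac{(m_++t)(m_--t)}{m_++m_-}=-\Big(\frac{-1}{m_++t}+\frac{-1}{m_--t}\Big)^{-1},$$
which is Herglotz. So $\mathcal M$ has an expansion \eqref{eqnExpansion} whose coefficients $\beta$ are positive semidefinite tensors. In particular the zeros $x$ of $D$ are simple, and $\beta_x$ is a positive multiple of $f_+(x)\odot f_+(x)$.

Let $\mathcal D=(\C\setminus\R)\cup(z_{-1},z_1)$, and let $\zeta\in\mathcal D\cap\overline\HH$ and $r=|\zeta|$. Choose a Jordan curve $\Gamma\subset\mathcal D$, symmetric about $\R$, which encloses $0$ and $\zeta$. Let $w(k)=\sqrt{k^2-2zk+r^2}$ be the branch outside $\Gamma$ with $w\sim k$ at infinity. Then $w(x)/x>0$ for $x\in Z\setminus\{0\}$. If $\psi=\psi_2k^{-2}+\cdots$ is holomorphic outside $\Gamma$, with values in symmetric bilinear forms, termwise integration gives
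\begin{equation}\label{eqnResidue}
 \frac1{2\pi i}\oint_\Gamma\psi(\mathcal M)\,dk=\psi_2(\beta_\infty)+\sum_{x\in Z\setminus\{0\}}\psi(x)(\beta_x).
\end{equation}

We look for matrices $F_\pm=1+H_\pm/k+\cdots$, holomorphic outside $\Gamma$, and $N_\pm$, holomorphic inside $\Gamma$, such that
\begin{equation}\label{eqnRH}
 F_\pm\,\mathcal J_\pm=N_\pm\ \text{ on }\Gamma,\qquad \mathcal J_\pm=\Big(f_\pm,\ \frac{wf_\mp+rf_\pm}{k}\Big).
\end{equation}

\begin{prop}\label{propSolvable}
This problem has a unique solution. It is real and analytic in $(z,r)$, and $\det N_\pm=\pm D$.
\end{prop}
\begin{proof}
We treat the upper sign. The determinant $Dw/k$ of $\mathcal J_+$ has winding number zero, so the problem is Fredholm of index zero \cite{CG}. It therefore suffices to show that a real row $\phi=\phi_1/k+\cdots$, holomorphic outside $\Gamma$, vanishes if $\phi\mathcal J_+$ extends holomorphically inside.

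In that case $u=\phi f_+$ and $\tilde u=w\phi f_-$ extend inside, with $\tilde u(0)=-ru(0)$. On $\Gamma$ we have $u\tilde u/(kD)=(w/k)\mathcal M(\phi,\phi)$, so \eqref{eqnResidue} gives
$$-\tfrac12ru(0)^2=\beta_\infty(\phi_1,\phi_1)+\sum_x\frac{w(x)}x\,\beta_x(\phi(x),\phi(x)).$$
Every term must vanish. Hence $\tilde u(0)=0$, $\beta_\infty(\phi_1,\cdot)=0$, and $\phi(x)f_\pm(x)=0$ at each zero $x$ of $D$.

Let $\Pi$ be the projection onto $f_+$ along $f_-$. It follows that the rows
$$\phi\Pi=\frac{u\det(\cdot,f_-)}D,\qquad \frac wk\,\phi(1-\Pi)=\frac{\tilde u\det(f_+,\cdot)}{kD}$$
are entire. Now $\phi\Pi y=\frac12\phi y+\mathcal M(\phi,\det(y,\cdot))$. For large $|k|$ we have $|\phi(k)-\phi(x)|\le C|k^{-1}-x^{-1}|$, so the term of $\mathcal M(\phi,\cdot)$ indexed by $x$ is at most $C|\beta_x|/x^2$. Thus both rows are bounded, and they tend to zero as $k\to i\infty$. So they vanish, and $\phi=0$.

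Finally, $(w/k)\det F_+=\det N_+/D$ is entire and tends to $1$.
\end{proof}

Enlarging $\Gamma$ does not change $F_\pm$. Note also that if $m_\pm$ are only real analytic germs with $m_\pm(0)=-1$, then \eqref{eqnRH} is uniquely solvable on a small circle for small $\zeta$, by perturbation of the solution $F_\pm=1$ at $\zeta=0$. The next proposition applies to this local solution too.

\begin{prop}\label{propSolution}
The matrix $S=H_+-H_-$ defines a positive solution $G$ of the first equation in \eqref{eqnEinstein}, with $\det G=\rho^2$ and with moment maps $H_\pm$. We have
\begin{equation}\label{eqnLinear}
 \partial F_\pm=\frac{A_\pm F_\pm}{k-\zeta},\qquad \bar\partial F_\pm=\frac{\bar A_\pm F_\pm}{k-\bar\zeta},\qquad wF_+=(k-z+S)F_-.
\end{equation}
On $(0,z_1)$, respectively $(z_{-1},0)$, the matrix $H_\pm(z)/z$ is the projection along $f_\pm(z)$ onto $v_0$, respectively $v_{-1}$.
\end{prop}
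\begin{proof}
Direct computation gives
$$w\mathcal J_-^{-1}\mathcal J_+=\begin{pmatrix}-r&k-2z\\k&r\end{pmatrix},\qquad
\mathcal J_\pm^{-1}\partial\mathcal J_\pm=\frac1{2(k-\zeta)}\begin{pmatrix}0&r/\zeta\\0&-1\end{pmatrix}.$$
By the first formula $wF_-F_+^{-1}$ is entire, and its expansion at infinity shows that it equals $k-z-S$. Its determinant is $w^2$, so $\tr S=0$ and $\det S=\rho^2$. This gives the last identity in \eqref{eqnLinear}.

By the second formula, the only singularity of $\partial F_\pm F_\pm^{-1}$ is a simple pole at $\zeta$. Expanding at infinity identifies the residue with $A_\pm=\partial H_\pm$, which gives the other two identities. The kernel of $A_\pm$ is spanned by $N_\pm(\zeta)(1,0)^t$ and its image by $N_\pm(\zeta)(-r,\zeta)^t$. The first matrix above kills $(-r,\zeta)^t$ when $k=\zeta$, so $SA_+=i\rho A_+$. Symmetrically $SA_-=-i\rho A_-$. These relations give \eqref{eqnH}. In particular $-iJ\partial S$ is $\partial$ of the real function $H_++H_-$, which gives the first equation in \eqref{eqnEinstein}.

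For real $\zeta=z$ we have $w=k-z$, and $1+H_\pm/(k-z)$ solves \eqref{eqnRH} with $H_\pm$ as stated. In particular $G(v_{-1},v_{-1})=-z(m_++m_-)>0$ on $(0,z_1)$, so $G$ is positive.
\end{proof}

\subsection{The conformal factor}

\begin{prop}\label{propWeights}
At each $\zeta\in\HH$ there are weights $p_x\ge0$ with $\sum_{x\in Z}p_x\le1$ such that
$$2\,d\nu=-\sum_{x\in Z}p_x\,d\log|\zeta-x|.$$
\end{prop}
\begin{proof}
Let $u_\pm=F_\pm f_\pm$ and $\tilde u=wF_+f_-=(k-z+S)u_-$. These are holomorphic inside $\Gamma$, and $\det(u_+,\tilde u)=kD$. Put $\Theta(k)=G(u_+,\tilde u)/(kD)$. Writing $u_\pm=u_\pm^1\ell+u_\pm^2\bar\ell$, we find
$$\frac{\Theta-i\rho}{\Theta+i\rho}=\frac{u_+^1}{u_+^2}\cdot\frac{u_-^2}{u_-^1}\cdot\frac{k-\zeta}{k-\bar\zeta}.$$
Since $u_\pm(\zeta)$ spans the kernel of $A_\pm$, this gives $\Theta(\zeta)=i\rho$ and $\Theta'(\zeta)=\alpha_+\alpha_-$.

The only pole of $\Theta$ inside $\Gamma$ is at $0$, with residue $-\frac12rG(u_+(0),u_+(0))\le0$. On $\Gamma$ we have $\Theta=(w/k)(F_+^*G)(\mathcal M)$. We apply \eqref{eqnResidue} to $\Theta/((k-\zeta)(k-\bar\zeta))$ and to $\Theta/(k-\zeta)^2$. This yields numbers $b_\infty,b_x\ge0$ with
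$$1=b_\infty+\sum_{x\in Z}\frac{b_x}{|x-\zeta|^2},\qquad \alpha_+\alpha_-=b_\infty+\sum_{x\in Z}\frac{b_x}{(x-\zeta)^2}.$$
The claim follows from \eqref{eqnAlpha}, with $p_x=b_x/|x-\zeta|^2$.
\end{proof}

It follows that
\begin{equation}\label{eqnNu}
 |2\,d\nu|\le\frac1{\dist(\zeta,Z)},\qquad 0\le-2\partial_\rho\nu\le\frac\rho{\dist(\zeta,Z)^2}\le\frac1\rho.
\end{equation}
Along a hyperbolic geodesic of $\HH$ starting at $x\in\R$, the functions $|\zeta-x|$ and $|\zeta-x|/|\zeta-y|$, for $y\in\R$, are non-decreasing. Therefore so is $|\zeta-x|e^{2\nu}$, and
\begin{equation}\label{eqnLower}
 |\zeta-x|\,e^{2\nu(\zeta)}\ge\liminf_{\zeta'\to x}|\zeta'-x|\,e^{2\nu(\zeta')}.
\end{equation}

\section{Riemannian Kerr and other examples}

This section illustrates theorem \ref{thmClass} and is not used in the proofs.

\begin{ex}
The constant pair gives flat $\R^4$. A Gibbons--Hawking metric with potential $\mathcal V=c+\sum_j1/(2|\zeta-z_j|)$ has, for a suitable marking, $m_+=-1$ and $m_-(z)=1-1/(z\mathcal V(z))$ on $(0,z_1)$.
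\end{ex}

\begin{ex}
Suppose that there are two fixed points, with $l=1$ and $a=0$. Then $m_\pm$ are rational and non-constant, and $m_+=-m_-$ has at most two solutions on the Riemann sphere. So $m_\pm$ are M\"obius maps, and \eqref{eqnIntegral} gives
$$m_\pm(k)=-1+\frac{(1\mp t)^2k}{1\pm t\mp2tk},\qquad -1<t<1.$$
These are the Riemannian Kerr metrics. Comparing the curvature of the invariant sphere at its poles gives $|t|=|\alpha|/x_+$ in the notation of \cite{D}.
\end{ex}

\begin{ex}
Let $P_k$ be the Legendre function of degree $k$. For $x\in\{0,\frac12\}$ put
$$m_\pm(k)=-P_k(\pm x)/P_{k-1}(\pm x).$$
The functions $X=P_{k-1}+P_k$ and $Y=P_{k-1}-P_k$ of $x$ satisfy $(1-x)X'=kY$ and $(1+x)Y'=-kX$, with $Y(1)=0$. So $\im(Y\bar X)>0$ for $k\in\HH$, which shows that $m_\pm$ are Herglotz. The recurrence $kP_k=(2k-1)xP_{k-1}-(k-1)P_{k-2}$ says that the pair is its own shift, with $l=1$ and $a=-2x$. Since $P_{-k}=P_{k-1}$, it is also its own reflection. We obtain explicit data for periodic metrics whose chains are those of \cite{KRWY} (for $x=0$) and of \cite{O} (for $x=\frac12$).
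\end{ex}

\section{Classification of complete toric Ricci-flat $4$-manifolds}

\subsection{Edges and corners}

Let $v_{-1}$ and $v_0$ rotate the coordinates $x$ and $y$ of $\C^2$. We map $\C^2$ to $\overline\HH$ by $\zeta=\frac12(|x|+i|y|)^2$, so that $X=|x|^2=r+z$ and $Y=|y|^2=r-z$.

\begin{lemma}\label{lemChart}
For any Herglotz pair, $\nu$ can be normalized so that $2re^{2\nu}\to1$ at $\zeta=0$. Then $e^{2\nu}|d\zeta|^2+G$ is a smooth metric on the part of $\C^2$ lying over $\mathcal D\cap\overline\HH$.
\end{lemma}
\begin{proof}
By propositions \ref{propSolvable} and \ref{propSolution}, there are analytic functions $g_1,g_2,g_3$ of $(X,Y)$ with
$$G=\begin{pmatrix}Xg_1&XYg_3\\XYg_3&Yg_2\end{pmatrix},\qquad g_1g_2-XYg_3^2=1,\qquad g_1(0)=1.$$
Hence $\det(s\,\partial_XG+t\,\partial_YG)=s^2YP_1+t^2XP_2+stP_3$ with $P_1,P_2,P_3$ analytic and $P_3(0)=1$. For $\Xi=2re^{2\nu}$, the second equation in \eqref{eqnEinstein} becomes
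$$(X\partial_X+Y\partial_Y)\log\Xi=1-P_3,\qquad(\partial_X-\partial_Y)\log\Xi=P_2-P_1.$$
So $\log\Xi$ is analytic away from the origin. Near the origin, the first equation shows that it is an analytic function plus a function homogeneous of degree zero. The second equation forces the latter to be constant.

Normalize so that $\Xi(0)=1$. On $Y=0$ we have $P_3=1+X\partial_X\log g_1$, so $\Xi=1/g_1=g_2$ there. Similarly $\Xi=g_1$ on $X=0$. The metric is
$$g_1|dx|^2+g_2|dy|^2+\frac{\Xi-g_1}{4X}dX^2+\frac{\Xi-g_2}{4Y}dY^2+2g_3\im(\bar x\,dx)\im(\bar y\,dy),$$
which is smooth and positive.
\end{proof}

\begin{prop}\label{propConstruct}
For an admissible pair, this metric extends to a complete simply connected toric Ricci-flat manifold with orbit space $\overline\HH$ and corners $Z$.
\end{prop}
\begin{proof}
Suppose that $l=z_1$ is finite, and put $v_1=-v_{-1}-av_0$. We apply the construction to the shifted pair, with origin $l$ and basis $(v_0,v_1)$. By \eqref{eqnShift}, its lines $\hat f_\pm$ are spanned by $v_{-1}\pm\mu_\pm(k)v_0$. Since $\mu_++\mu_-=k(m_++m_-)/(k-l)$, it has the same set $Z$.

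On $(0,l)$, proposition \ref{propSolution} gives $\hat H_\pm=H_\pm-H_\pm(l)$, where $H_+(l)=H_-(l)$. By lemma \ref{lemAxis} and analyticity, the two constructions give the same $G$. They give the same $\nu$, because smoothness forces $e^{2\nu}G(v_{-1},v_{-1})=1$ on this rod. So lemma \ref{lemChart} extends the metric smoothly over $z_1$ and the next rod. The relation $v_{-1}+v_1=-av_0$ says that the sphere over $[0,l]$ has self-intersection $a$.

We continue in this way to the right. Exchanging $v_{-1}$ with $v_0$ and $z$ with $-z$ replaces $H_\pm$ by $-H_\pm$ and the pair by its reflection, so we can also continue to the left. The resulting manifold is simply connected, because its orbit space is contractible and it has a fixed point. By \eqref{eqnLower} we have $e^{2\nu}\ge1/(2|\zeta|)$, so it is complete.
\end{proof}

\subsection{Global Weyl coordinates}

\begin{lemma}\label{lemWeyl}
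For a complete simply connected toric Ricci-flat manifold, $\zeta:B\to\overline\HH$ is a homeomorphism, and $|\alpha_\pm|\le1$.
\end{lemma}
\begin{proof}
By proposition \ref{propSchwarz} in the appendix, $d\rho\ne0$ and $|\alpha_\pm|\le1$ in the interior of $B$. By \eqref{eqnAlpha}, $\log\rho$ and $\nu$ stay bounded along any path of finite length for the metric $|d\zeta|^2/\rho^2$. Such a path has finite $h$-length and converges in the interior. So this metric is complete, and $\zeta$ maps the interior of $B$ diffeomorphically onto $\HH$.

At the boundary $\zeta$ is a local homeomorphism to $\overline\HH$, so it is injective on $B$. If it missed some $x\in\R$, then $1/|\zeta-x|$ would be a non-constant positive harmonic function on $M$. This contradicts Yau's Liouville theorem \cite{Y}.
\end{proof}

For later use we now allow cone angles.

\begin{defn}
A \emph{conical solution} is a solution of \eqref{eqnEinstein} on $\overline\HH$ with complete $h$ and at least one corner, such that near each boundary point $h+G$ is a smooth metric for some choice of lattice in $\mathfrak t$.
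\end{defn}

Proposition \ref{propSchwarz} applies to conical solutions, so they satisfy $|\alpha_\pm|\le1$. By \eqref{eqnAlpha}, \emph{the map $\Phi$ is $1$-Lipschitz for the hyperbolic metric of $\HH$}.

At a corner we use as basis the generators of the local lattice, multiplied by a common factor so that their determinant is $1$. Place the corner at $0$. The twist potential of $v_{-1}$ is $O(z^2)$ on the rod of $v_0$, so $E_\pm=z+O(z^2)$ there. Thus $m_\pm=-E_\pm/z$ are real analytic germs with $m_\pm(0)=-1$.

\subsection{The Herglotz property}

\begin{prop}\label{propHerglotz}
At each corner of a conical solution, the germs $m_\pm$ extend to a Herglotz pair. The solution is the one constructed from this pair, and $Z$ is its set of corners.
\end{prop}
\begin{proof}
By lemma \ref{lemAxis}, $G$ agrees near the corner with the local solution of \eqref{eqnRH}. By analyticity, the description of $H_\pm$ in proposition \ref{propSolution} holds along the whole of both adjacent rods. It continues the lines $f_\pm$ real analytically over $(z_{-1},z_1)$, where $z_{\pm1}$ now denote the neighbouring corners. Also by analyticity, the system
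$$d\phi=\Big(\frac{A_+\,d\zeta}{k-\zeta}+\frac{\bar A_+\,d\bar\zeta}{k-\bar\zeta}\Big)\phi=(k-z-S)^{-1}dH_+\,\phi$$
is integrable everywhere. The second expression shows that it is regular at the fixed point.

Fix $k\in\HH$. The system has a regular singularity at $\zeta=k$, with exponents $0$ and $-\frac12$. So it has exactly one line of solutions which are analytic there, namely the line fixed by the monodromy. This line depends holomorphically on $k$. For small $k$ it is spanned by the first column of $N_+$, whose value at the corner is $f_+(k)$. Evaluation at the corner therefore continues $m_+$ meromorphically to $\HH$.

Let $\phi=\phi_1\ell+\phi_2\bar\ell$ be such a solution, and put $Q=i\det(\phi,\bar\phi)=|\phi_2|^2-|\phi_1|^2$. Along a hyperbolic geodesic starting at $k$, the form $dt=d\log\frac{k-\zeta}{\bar k-\zeta}$ is real and positive. With $|w|^2=|k-\zeta||k-\bar\zeta|$, the system gives
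$$d\big(|w|Q\big)=|w|\Big(\tfrac12|\phi_1|^2+\tfrac12|\phi_2|^2+\re(\alpha_+\bar\phi_1\phi_2)\Big)dt .$$
This is non-negative because $|\alpha_+|\le1$. Since $|w|Q$ vanishes at $\zeta=k$, we get $Q\ge0$ everywhere. At the corner this says that $\im m_+(k)\ge0$. The same argument applies to $m_-$, and at every other corner.

The moment maps based at the next corner $l=z_1$ are $H_\pm-H_\pm(l)$, and $H_+(l)=H_-(l)$ because $S(l)=0$. Taking kernels on $(0,l)$, we find that the lines belonging to that corner are spanned by $v_{-1}\pm\mu_\pm v_0$, with $\mu_\pm$ as in \eqref{eqnShift}. So the functions belonging to any two corners are related by M\"obius transformations with real rational coefficients in $k$. Those belonging to $z_j$ extend across $(z_{j-1},z_{j+1})$ with real values, and these intervals cover $\R$. Hence $m_\pm$ are meromorphic on $\C$.

The set $Z$ is the same for each corner, and it meets $(z_{j-1},z_{j+1})$ only in $z_j$, since $G\neq0$ on the open rods. So $Z$ is the set of corners. The two solutions agree on $\HH$ by analyticity.
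\end{proof}

\subsection{Classification results}

\begin{proof}[Proof of theorem \ref{thmClass}]
By lemma \ref{lemWeyl} and proposition \ref{propHerglotz}, a marked manifold gives a Herglotz pair which determines $G$. Smoothness fixes the constant in $\nu$, so the pair determines the manifold.

If there is a next corner $l$, its basis is $(v_0,v_1)$ with $v_1=-v_{-1}-av_0$ for an integer $a$. Its lines are spanned by $v_{-1}\pm\mu_\pm v_0$, so its pair is given by \eqref{eqnShift}. The condition $\hat m_\pm(0)=-1$ is then \eqref{eqnIntegral}. Repeating this in both directions shows that the pair is admissible. The converse is proposition \ref{propConstruct}.
\end{proof}

\begin{proof}[Proof of corollary \ref{corStructure}]
The function $1/|\zeta|$ is a multiple of a positive Green's function on $M$. The Li--Yau estimate \cite{LY} gives $1/|\zeta|\ge cs^2/\Vol B(s)$ at distance $s$ from the marked point. On the ray $z=0$ we have $s\le C|\zeta|$ for large $s$, by \eqref{eqnNu}. So $\Vol B(s)\ge cs^3$.

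The set $Z$ is finite exactly when $\mathcal M$ is rational, which happens exactly when $m_\pm$ are.

Finally, $(km_\pm)'(l)=m_\pm(l)+lm_\pm'(l)\ge-1$, with equality only if $m_\pm$ is constant. So $|a|\le1$ unless, say, $m_+$ is constant. In that case $F_+(v_{-1}-v_0)$ is entire and hence constant, so the Ernst potential $E_+$ of $v_{-1}-v_0$ vanishes. This is the Gibbons--Hawking condition.
\end{proof}

\section{Application: arbitrary infinite chains}

We now prove theorem \ref{thmChains}. Identify the lattice of $\T$ with the hexagonal lattice, and fix $\det$ so that it has covolume one. A sequence of signs gives a sequence of shortest lattice vectors: $v_j$ is obtained by rotating $v_{j-1}$ through $120^\circ$ if $\epsilon_j=1$, and through $60^\circ$ if $\epsilon_j=-1$. Then
$$\det(v_{j-1},v_j)=1,\qquad |\det(v_j,v_{j'})|\le1,\qquad v_{j-1}+v_{j+1}=-\tfrac12(\epsilon_j+\epsilon_{j+1})v_j.$$
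We will solve the problem for finite chains, allowing cone angles on the two unbounded rods, and then take a limit. Constants $C,c>0$ are universal unless we indicate otherwise.

\subsection{Estimates near a rod}

Consider a conical solution in which $v_j$ vanishes on the rod $I_j=(z_j,z_{j+1})$. On $I_j$ put $V_j=\lim_{\rho\to0}\rho^2/G(v_j,v_j)$. By lemma \ref{lemChart}, applied in a rescaled basis, $e^{2\nu}V_j$ is a constant $c_j^2$. The metric is smooth along $I_j$ when $c_j=1$. The same lemma shows that $2|\zeta-z_j|e^{2\nu}\to c_{j-1}c_j$ at $z_j$. If $m_\pm$ is the pair at $z_j$, then for points of $I_j$ and $I_{j-1}$ respectively,
\begin{equation}\label{eqnV}
 V_j(z_j+t)=-\frac{c_j}{c_{j-1}}\,t\sum_\pm m_\pm(t),\qquad V_{j-1}(z_j-t)=-\frac{c_{j-1}}{c_j}\,t\sum_\pm\check m_\pm(t).
\end{equation}
For real $x$ we write $\delta(x)=\dist(x,Z)$.

\begin{lemma}\label{lemRod}
\begin{enumerate}
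\item[(a)] For $x\in I_j$ and $\delta=\delta(x)$,
$$V_j(x)\le\frac{\delta^2}{G(v_j,v_j)(x+i\delta)}\le CV_j(x).$$
\item[(b)] On $I_j$ we have $V_j(z_j+t)\le2t\,c_j/c_{j-1}$. If $I_{j-1}$ has length at most $t$, the factor $2$ can be replaced by $2-(1+4c_j/c_{j-2})^{-1}$. The reflected statements also hold.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The function $f=\log\rho-\log\Phi(v_j,v_j)$ is superharmonic in the ball of radius $\delta$ about $x$, and equals $\log V_j$ on the axis. Since $\Phi$ is $1$-Lipschitz, $f$ is non-decreasing in $\rho$, and $f\ge f(x+i\delta)-2\log(\delta/\rho)-C$ in the ball. The first fact gives the first inequality. The second fact and the mean value inequality give the other.

(b) The first claim holds because $m_\pm\ge-1$ on the rod. For the second, scale so that $I_{j-1}$ has length $1$, and put $\theta=c_j/c_{j-2}$. Comparing the two expressions \eqref{eqnV} for $V_{j-1}$ at $z_{j-1}$ gives $\sum\check m_\pm(1)=0$ and $\sum\check m'_\pm(1)=2\theta$. So one of the two functions satisfies $\check m(1)\ge0$ and $\check m'(1)\le2\theta$.

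By \eqref{eqnExpansion}, $\check m(k)=-1+\int k(1-sk)^{-1}d\sigma(s)$ for a positive measure $\sigma$ on $\{s<1\}$. The Cauchy--Schwarz inequality gives $1\le2\theta\,\sigma(\R)$. If $m(1)\ge0$ we are done, since $m$ is non-decreasing. Otherwise $\check m$ has no pole in $[-1,0]$, so $\sigma$ is supported in $(-1,1)$ and
$$-\check m(-1)=1+\int\frac{d\sigma}{1+s}\ge1+\frac1{4\theta}.$$
Hence $-m(t)\le-m(1)\le1-(1+4\theta)^{-1}$.
\end{proof}

\subsection{Finite chains}

Fix a finite chain $v_0,\dots,v_n$ with $n\ge2$ and $v_n\ne\pm v_0$. Let $\Phi_0$ be the flat solution for which $G$ is diagonal in the basis $(v_0,v_n)$, with entries $|\zeta|+z$ and $|\zeta|-z$. We use the following known existence result, which is the ALE case of \cite[Theorem 4.24]{LS1} and \cite[Theorem 1.1]{KL}. The behaviour of the solution at the axis and at infinity is also established by the closed formula of \cite{ADN}.

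\begin{theorem}[\cite{LS1,KL,ADN}]
For any corners $z_1<\dots<z_n$ there is a conical solution with rod vectors $v_0,\dots,v_n$ such that $d(\Phi,\Phi_0)\to0$ at infinity.
\end{theorem}

We always take $z_1=0$ and $z_n=1$, and write $l_j$ for the length of $I_j$. Let $\Phi,\Phi'$ be two such solutions, where we allow $\Phi'=\Phi_0$. Let $\Sigma\subset[0,1]$ be the set where their rod vectors are not parallel. Then
\begin{equation}\label{eqnCompare}
 d(\Phi,\Phi')(\zeta)\le\int_\Sigma\frac{dx}{|\zeta-x|}.
\end{equation}
This is Weinstein's argument \cite{W}. The left side is subharmonic off the axis and tends to zero at infinity. It is bounded near the common rods, and is locally at most $2\log(1/\rho)+O(1)$ by the Lipschitz bound. So the difference of the two sides extends subharmonically across the axis, except possibly at finitely many points. These points are removable, because the growth there is logarithmic.

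By \eqref{eqnCompare} and interior elliptic estimates, $\Phi$, $d\nu$ and $V_j$ depend continuously on the lengths. By \eqref{eqnNu}, so do the ratios of the $c_j$. We normalize $\nu$ by $\min_{0<j<n}c_j=1$. On the unbounded rods $V\sim2|z|$, so lemma \ref{lemRod}(b) gives $c_0\ge c_1$ and $c_n\ge c_{n-1}$. Thus all $c_j\ge1$, and \eqref{eqnLower} gives
\begin{equation}\label{eqnCorner}
 2|\zeta-z_j|\,e^{2\nu}\ge c_{j-1}c_j\ge1.
\end{equation}

\begin{defn}
For $0<\eta<1/n$, the solution is \emph{$\eta$-balanced} if every bounded rod has $l_j\ge\eta$, and has $c_j=1$ whenever $l_j>\eta$.
\end{defn}

Balanced solutions exist. Indeed, send $(l_j)$ to the point of the simplex $\{l_j\ge\eta,\ \sum l_j=1\}$ nearest to $(l_j-c_j)$. This map has a fixed point by Brouwer's theorem, and a fixed point is $\eta$-balanced.

The next lemma is the key estimate. It says that a rod cannot be much shorter than a scale at which the metric is not collapsed. The selection of an almost flat scale is in the spirit of \cite{CN}.

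\begin{lemma}\label{lemScale}
For every $K$ there is an $R=R(K)$, independent of the chain and of $\eta$, with the following property. Let $z_j$ be an endpoint of a rod of length $l$ in an $\eta$-balanced solution. If $s\le1$ and $s\,e^{2\nu}(z_j+is)\le K$, then $s\le Rl$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence of counterexamples with $s/l\to\infty$. On the vertical line above $z_j$, the function $\rho e^{2\nu}$ is non-decreasing, and it lies in $[\frac12,K]$ for $\rho\le s$. Its logarithmic derivative is $\frac12(1+\re\alpha_+\alpha_-)$. So there are heights $s'\le s$, with $s'/l\to\infty$, at which $\alpha_+\alpha_-\to-1$.

We translate and scale so that $z_j=0$ and $s'=1$, and apply elements of $SL(\mathfrak t)$ so that $\Phi(i)$ is fixed. This does not change the $c_j$. A subsequence converges smoothly on compact subsets of $\HH$.

\emph{The limit is flat.} It has $|\alpha_\pm|\le1$, with equality at $i$. By \eqref{eqnU} and the strong maximum principle, $|\alpha_\pm|\equiv1$. Then $\partial\nu$ is holomorphic, by \eqref{eqnBase}. By \eqref{eqnAlpha}, $4\partial\nu=-1/(\zeta-x(\zeta))$ with $x(\zeta)\in\R\cup\{\infty\}$. So $x$ is constant, and $x=x(i)=0$. Thus $e^{2\nu}$ is a multiple of $1/|\zeta|$. By \eqref{eqnAlpha} again, $\Phi$ is a unit speed curve composed with the harmonic function $\log((|\zeta|+z)/\rho)$, and this curve must be a geodesic. So $G$ is diagonal with entries $|\zeta|\pm z$ in some unimodular basis.

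\emph{Two long rods.} By \eqref{eqnCorner}, the corners accumulate only at $0$ and $\infty$. So there are rods $I_{j'}\ni-1$ and $I_{j''}\ni1$ which exhaust the two half-axes. The rod of length $l$ lies between them, so $j''\ge j'+2$. They are not both unbounded, because the bounded rods now have total length at least $1$. By reflection we may assume that $I_{j'}$ is bounded. It is longer than the rod of length $l$, so $c_{j'}=1$. Also $c_{j''}\le3K$, by \eqref{eqnCorner}. By \eqref{eqnNu}, $\nu$ converges up to the axis at $\pm1$. Therefore
\begin{equation}\label{eqnRatio}
 V_{j''}(1)=(1+o(1))\,c_{j''}^2\,V_{j'}(-1).
\end{equation}

\emph{A lower bound.} Let $y'$ and $y''$ be multiples of $v_{j'}$ and $v_{j''}$ of unit length at $i$. We may assume that they converge. By lemma \ref{lemRod}(a), the superharmonic functions $f''=\log(\rho^2/G(y'',y''))$ are uniformly bounded near $1$. So the limit of $y''$ vanishes on the positive axis, and $f''\to\log(|\zeta|+z)$ in $L^1$ near $1$. Hence $\liminf f''(1)\ge\log2$.

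The same argument applies to the function $f'$ formed from $y'$, at $-1$, and it shows that $|\det(y',y'')|\to1$. Now
$$\det(v_{j'},v_{j''})^2\,V_{j'}(-1)V_{j''}(1)=\det(y',y'')^2\,e^{f'(-1)+f''(1)}\ge4-o(1).$$
Since $|\det(v_{j'},v_{j''})|\le1$, this and \eqref{eqnRatio} give $V_{j''}(1)\ge2c_{j''}-o(1)$. But lemma \ref{lemRod}(b) gives
$$V_{j''}(1)\le\Big(2-\frac1{1+12K}\Big)c_{j''}+o(1),$$
which is a contradiction.
\end{proof}

\begin{prop}
For every finite chain there are lengths with $c_1=\dots=c_{n-1}=1$.
\end{prop}
\begin{proof}
The longest bounded rod of an $\eta$-balanced solution has length at least $1/n$, so it has $c_j=1$. By \eqref{eqnCompare} and lemma \ref{lemRod}(a), $e^{2\nu}=1/V_j\le C(n)$ at its midpoint. By \eqref{eqnNu}, $e^{2\nu}\le C(n)$ at height $1$ above every corner. Lemma \ref{lemScale} then bounds all the lengths below independently of $\eta$. It remains to take $\eta$ smaller than this bound.
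\end{proof}

From now on we use these solutions. Let $\Omega=\{\zeta\in\HH:\rho\ge\delta(z)\}$. Its complement is a union of \emph{tents}, one over each rod.

\begin{lemma}\label{lemBounded}
The map $\Phi$ sends $\Omega\cap\{\frac14\le z\le\frac34\}$ into a fixed compact subset of $\mathcal H$. Consequently $e^{-2\nu}=V_j\ge c\,\delta$ on the rods in $[\frac14,\frac34]$.
\end{lemma}
\begin{proof}
The three rod directions are the vertices of an ideal triangle in $\mathcal H$. The distance from $\Phi$ to this triangle is subharmonic and bounded, and it tends to zero at infinity. So $\Phi$ takes values in the triangle.

For a rod vector $v$, let $f_v$ be the distance from $\Phi$ to the side opposite to $v$. It is subharmonic, it is bounded near the rods of the other two directions, and
$$f_v\le C+\max\{0,-\log\Phi(v,v)\}.$$
Consider the complement of the tents over the rods of $\pm v$. On a bounded rod, lemma \ref{lemRod}(b) gives $V_j\le2\delta$. So on the sides of its tent lemma \ref{lemRod}(a) gives $\Phi(v,v)\ge c$, and hence $f_v\le C$. On the sides of an unbounded tent, \eqref{eqnCompare} and the Lipschitz bound give $f_v\le C+\max\{0,\log(1/\rho)\}$. At infinity in our region, $f_v\le C$. The maximum principle now gives
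$$f_v\le C+|\zeta|^{-1}+|\zeta-1|^{-1}\qquad\text{on }\Omega.$$
The points within a given distance of all three sides form a compact set. The last claim follows from lemma \ref{lemRod}(a).
\end{proof}

\subsection{The limit}

\begin{prop}\label{propLimit}
Every sequence $(\epsilon_j)$ is realized by a complete smooth solution for which $\Phi(\Omega)$ is bounded and $V_j\ge c\,\delta$, and for which the conclusion of lemma \ref{lemScale} holds for all $s$.
\end{prop}
\begin{proof}
We first derive two bounds for finite chains. Let $z_j\in[\frac13,\frac23]$ have adjacent rods of lengths $l\le l'$, and put $s=\min\{l'/2,\frac1{12}\}$. Lemma \ref{lemBounded}, applied on the longer rod at distance $s$ from $z_j$, and \eqref{eqnNu} give $s\,e^{2\nu}(z_j+is)\le C$. So lemma \ref{lemScale} gives
\begin{equation}\label{eqnNeighbours}
 \min\{l',\tfrac16\}\le Cl.
\end{equation}
Next suppose that a closed rod containing $\frac12$ has length at least $\gamma$. In the same way we get $e^{2\nu}\le C(\gamma)$ at height $1$ above every corner. So all lengths are at least $c(\gamma)$, and $n$ is bounded in terms of $\gamma$. Thus the length of this rod tends to zero as $n\to\infty$. By \eqref{eqnNeighbours}, so do the lengths of any fixed number of its neighbours.

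Given $N$, form a finite chain by repeating the block $\epsilon_{-N},\dots,\epsilon_N$ many times. If necessary, add one more sign so that $v_n\neq\pm v_0$. With enough repetitions, a whole copy of the block lies within $1/N$ of $\frac12$. We number the corners according to this copy, and translate and scale so that $z_0=0$ and $z_1=1$.

Let $N\to\infty$. By \eqref{eqnNeighbours}, along a subsequence each $l_j$ converges to a positive limit. If $|z_j|\le L$, then $e^{2\nu}(z_j+i)\le C(L)$ by \eqref{eqnNu}, so lemma \ref{lemScale} gives $l_j\ge c(L)$. Hence the limiting corners do not accumulate in $\R$.

Let $m$ be either function of the pair at $z_j$. Then $(1+m)/(1-m)$ is Herglotz, vanishes at $0$, and has no pole on the two adjacent rods. It is bounded at the midpoint of $I_j$, by \eqref{eqnV} and lemma \ref{lemBounded}. By \eqref{eqnExpansion}, a subsequence converges locally uniformly on the domain $\mathcal D$ of each corner. The relations \eqref{eqnShift} between consecutive corners pass to the limit, with $a=\frac12(\epsilon_j+\epsilon_{j+1})$. They show that the limiting functions are meromorphic on $\C$ and form an admissible pair.

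Theorem \ref{thmClass} now gives the manifold. The solution of \eqref{eqnRH} depends continuously on the data on $\Gamma$, so the estimates pass to the limit.
\end{proof}

\begin{lemma}\label{lemKasner}
After scaling, this solution satisfies $c\le l_j\le C$ for all $j$. Moreover, as $\rho\to\infty$ and uniformly in $z$,
$$\rho\,|d\Phi|=O(1/\log\rho),\qquad e^{2\nu}=\rho^{-1/2}\big(1+O(1/\log\rho)\big).$$
\end{lemma}
\begin{proof}
Let $W=\log(\rho e^{2\nu})$. It is non-decreasing in $\rho$, and $\rho|dW|\le1$. By \eqref{eqnCorner} and the bound $V_j\ge c\,\delta$, we have $|W|\le C$ on $\partial\Omega$. From \eqref{eqnAlpha} and \eqref{eqnBase} we get $\Delta W=-|\partial_z\Phi|^2$. So $W+\cosh d(\Phi,o)$ is subharmonic for any $o\in\mathcal H$. Let $\Psi$ be the nearest point projection of $\Phi$ to a fixed ball about $o$ containing $\Phi(\Omega)$.

Fix $x\in\R$, and consider radii $s$ with $W_s:=W(x+is)\ge1$. On the ball of radius $s$ about $x$ in $\R^3$ we have
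$$W_s-\log(s/\rho)-C\le W\le W_s+C.$$
Let $\tilde\Psi$ be the harmonic map on this ball with boundary values $\Psi$. On the part of the ball in $\Omega$, the function $d(\Psi,\tilde\Psi)$ is bounded and subharmonic. There the function $W_s+C-W-\cosh d(\Phi,o)$ is non-negative and superharmonic, and it is at least $W_s$ on $\partial\Omega$. The maximum principle gives
\begin{equation}\label{eqnReplace}
 d(\Psi,\tilde\Psi)\le C\,\frac{1+\log(s/\rho)}{W_s}.
\end{equation}
This also holds outside $\Omega$, since there $\log(s/\rho)\ge W_s-C$.

Let $\omega(s)$ be the minimum over $o'\in\mathcal H$ of the mean of $d(\Psi,o')$ on the sphere of radius $s$. By subharmonicity and Cheng's gradient estimate \cite{Ch}, $d(\tilde\Psi,o')+s|d\tilde\Psi|\le C\omega(s)$ on the ball of radius $s/2$. With \eqref{eqnReplace}, this gives $\omega(\theta s)\le\frac12\omega(s)+C/W_s$ for a fixed small $\theta$. Since $\omega$ is bounded and $W_s$ is non-decreasing, iteration from infinity yields $\omega(s)\le C/W_s$.

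We now use \eqref{eqnReplace} and the gradient estimate near $x+is/4$. They show that $\rho|d\Phi|\le C/W$ wherever $W$ exceeds a large constant $W_0$. By \eqref{eqnAlpha}, the function $u=W-\frac12\log\rho$ satisfies
$$\rho|du|=\tfrac12|\alpha_+\alpha_-|\le C/W^2$$
there. So along a vertical line, once $W\ge W_0$, the function $W$ grows linearly in $\log\rho$, and $u=u_\infty+O(1/W)$. The limit $u_\infty$ is the same on all vertical lines, because they are asymptotic in $\HH$. We scale it to zero.

By lemma \ref{lemScale}, $W(z_j+iRl_j)\ge W_0$ for a fixed $R$. So $u$ is bounded at the top of each tent. Since $W$ is bounded there too, $c\le l_j\le C$. The stated asymptotics follow.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmChains}]
Take the manifold of proposition \ref{propLimit}. By lemma \ref{lemKasner} and the bound $V_j\ge c\,\delta$, the pairs at its corners lie in a compact family of admissible pairs. So each region $\{\rho\le\text{const}\}$ has bounded geometry. For large $\rho$ the metric is uniformly equivalent to the Kasner metric
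$$\rho^{-1/2}|d\zeta|^2+\rho\,(d\theta_1^2+d\theta_2^2),$$
and interior estimates for $\Phi$ show that its curvature is $O(\rho^{-3/2})$. So the whole manifold has bounded geometry. The distance from a fixed point is comparable to $|\zeta|^{3/4}$ at large distances, and $\{|\zeta|\le L\}$ has volume comparable to $L^{5/2}$. This gives the exponent $\frac{10}3$.

The manifold is simply connected and not flat, so its holonomy is $SO(4)$ unless it is hyperk\"ahler for one orientation. In that case some non-zero $x\in\mathfrak t$ is triholomorphic, so that $H_+x=0$ or $H_-x=0$. Then $m_+$ or $m_-$ is constant and $|a|=2$, which is false.

Finally, $\T$ is a maximal torus of the isometry group, since a larger torus would fix the isolated fixed points of $\T$ and act faithfully on a tangent space. Maximal tori are conjugate, so the chain of spheres, with its self-intersection numbers up to an overall sign, is a homothety invariant.
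\end{proof}

\appendix
\section{Appendix: A Schwarz lemma}

\begin{prop}\label{propSchwarz}
Let $g=h+G$ be Ricci-flat over the interior of a surface $B$. Assume that $(B,h)$ is complete with geodesic edges and right-angled corners, that $\rho$ vanishes on the non-empty boundary, and that the curvature of $g$ is bounded over compact subsets of $B$. Then $d\rho\ne0$ and $|\alpha_\pm|\le1$ in the interior.
\end{prop}

Let $\xi$ be any conformal coordinate, with $h=e^{2\nu}|d\xi|^2$. View $\Phi$ as a map $\tau=\tau_1+i\tau_2$ to the upper half-plane. Put $p=\tau_\xi/\tau_2$, $q=\tau_{\bar\xi}/\tau_2$ and $c=\rho_\xi/\rho$, and let
$$\lambda=e^{-2\nu}(|p|^2-|c|^2),\qquad\lambda'=e^{-2\nu}(|q|^2-|c|^2).$$
In an orthonormal frame with $e_1,e_2$ horizontal, these are the curvature components $K\pm R_{1234}$, where $K$ is the curvature of $h$. So they are locally bounded on $B$. By \eqref{eqnAlpha}, the inequalities $|\alpha_\pm|\le1$ say that $\lambda,\lambda'\le0$.

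Let $\nabla=\partial_\xi+i(\tau_1)_\xi/\tau_2$ and $\bar\nabla=\partial_{\bar\xi}+i(\tau_1)_{\bar\xi}/\tau_2$, so that $[\bar\nabla,\nabla]=\frac12(|p|^2-|q|^2)$. The Ricci-flat equations are
\begin{gather}
 c_{\bar\xi}=-|c|^2,\qquad \bar\nabla p=\nabla q=-\tfrac12(cq+\bar cp),\nonumber\\
 c_\xi-2\nu_\xi c+\tfrac12c^2+\tfrac12p\bar q=0,\qquad -8\nu_{\xi\bar\xi}=|p|^2+|q|^2-2|c|^2.\label{eqnBase}
\end{gather}
In particular,
\begin{equation}\label{eqnHessian}
 \rho^{-1/2}\operatorname{Hess}\rho^{1/2}=\tfrac12Kh-\tfrac14\Phi^*g_{\mathcal H}.
\end{equation}

Put $U=\rho^{3/2}\lambda$ and $\chi=\nabla p+(c-2\nu_\xi)p$. Substituting the equations above gives
$$U_\xi=\rho^{3/2}e^{-2\nu}\,\bar p\,\chi,\qquad \bar\nabla\chi=-\tfrac12\bar c\chi+\tfrac34(|p|^2-|c|^2)p.$$
Differentiating the first identity and using the second, we obtain
\begin{equation}\label{eqnU}
 U_{\xi\bar\xi}=\rho^{3/2}e^{-2\nu}|\chi|^2+\tfrac34|p|^2U.
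\end{equation}
Let $L=\Delta_g+2\langle d\log\rho,d\,\cdot\,\rangle$, acting on invariant functions. Then \eqref{eqnU} says that
$$L\lambda=3\lambda^2+4e^{-4\nu}|\chi|^2.$$
The same holds for $\lambda'$, by symmetry. Also $L\rho^{-2}=0$.

\begin{proof}[Proof of proposition \ref{propSchwarz}]
Suppose that $\mu=\max\{\lambda,\lambda'\}$ is positive somewhere, and let $A=27$. There is an interior point $x$ with $\mu(x)>0$ such that $\mu\le4\mu(x)$ within distance $A/\sqrt{\mu(x)}$ of $x$. Otherwise we could construct a Cauchy sequence along which $\mu\to\infty$. By scaling and symmetry we may assume that $\mu(x)=\lambda(x)=1$.

Let $s$ be the distance from $x$ in $B$. Minimizing geodesics between interior points stay in the interior. Along them, for $s<A$, equation \eqref{eqnHessian} gives $(\rho^{1/2})''\le2\rho^{1/2}$, and hence $(\log\rho^{1/2})'\le1/s+\sqrt2$. Together with the Laplacian comparison $\Delta_gs\le3/s$, this gives $Ls\le7/s+6$ in the barrier sense. It follows that $b=26A^3(A^2-s^2)^{-2}$ satisfies $Lb\le3b^2$.

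For $\eta>0$, the function $\lambda-\eta\rho^{-2}-b$ tends to $-\infty$ at $\partial B$ and at $s=A$. At a positive maximum we would have $0\ge3\lambda^2-3b^2>0$. So it is non-positive. Letting $\eta\to0$ gives $1=\lambda(x)\le26/27$, which is absurd.

Hence $\lambda,\lambda'\le0$. Now \eqref{eqnHessian} gives $|\operatorname{Hess}\log\rho|\le C|d\log\rho|^2$. So if $d\rho$ vanished at an interior point it would vanish identically. This is impossible, since $\rho=0$ on the boundary.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} G. A. Alekseev, \emph{Monodromy transform approach to solution of the Ernst equations in General Relativity}, arXiv:gr-qc/9912109.
\bibitem{AKL} M. Anderson, P. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989).
\bibitem{ADN} L. Andersson, M. Dahl and G. Nilsson, \emph{On the Geroch conjecture for toric gravitational instantons}, arXiv:2610.41875.
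\bibitem{ACG} V. Apostolov, D. Calderbank and P. Gauduchon, \emph{Ambitoric geometry I: Einstein metrics and extremal ambik\"ahler structures}, J. Reine Angew. Math. 721 (2016).
\bibitem{BG} O. Biquard and P. Gauduchon, \emph{On toric Hermitian ALF gravitational instantons}, Comm. Math. Phys. 399 (2023).
\bibitem{BL} K. Broder and R. Lafuente, \emph{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.
\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension $4$ conjecture}, Ann. of Math. 182 (2015).
\bibitem{CD} X. Chen and C. Dong, \emph{Einstein metrics with torus symmetry on $S^4$ and $\R^4$}, arXiv:2610.12210.
\bibitem{Ch} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{CG} K. Clancey and I. Gohberg, \emph{Factorization of matrix functions and singular integral operators}, Birkh\"auser, 1981.
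\bibitem{D} K. Dixon, \emph{Regular ambitoric $4$-manifolds: from Riemannian Kerr to a complete classification}, arXiv:1604.03156.
\bibitem{HE} I. Hauser and F. J. Ernst, \emph{Proof of a Geroch conjecture}, J. Math. Phys. 22 (1981).
\bibitem{KRWY} M. Khuri, M. Reiris, G. Weinstein and S. Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. 20 (2024).
\bibitem{KL} H. Kunduri and J. Lucietti, \emph{On the existence of toric ALE and ALF gravitational instantons}, arXiv:2604.15159.
\bibitem{LS1} M. Li and S. Sun, \emph{Gravitational instantons and harmonic maps}, arXiv:2507.15284.
\bibitem{LS2} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.
\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem{O} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.
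\bibitem{W} G. Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. 43 (1990).
\bibitem{Y} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975).
\end{thebibliography}

\end{document}
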